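# A nearly polynomial Bogolyubov theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subseteq\mathbb F_p^n$ have density $\alpha$, and put $L=\ln(2/\alpha)$. We prove that for every $k\ge2$ the set $kA-kA$ contains a subspace of codimension $O_p(kL^{k/(k-1)})$. Thus the polynomial Bogolyubov conjecture, in its form with boundedly many summands, holds up to an arbitrarily small loss in the exponent of $L$. The best previous exponent for any fixed $k$ was $2$. The result comes from an almost-periodicity theorem whose exponent is optimal for every $k$. We also lower the exponent in the bilinear Bogolyubov theorem from $80$ to $3+\varepsilon$.

## 1. Introduction

Fix a prime $p$, and let $G$ be a finite vector space over $\mathbb F_p$. Unless stated otherwise, the constants $C,c>0$ and those in $O(\cdot)$ depend only on $p$. For a set of density $\alpha>0$ we write $L=\ln(2/\alpha)$.

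Bogolyubov's theorem says that if $A\subseteq G$ has density $\alpha$, then $2A-2A$ contains a subspace whose codimension is bounded in terms of $\alpha$. The polynomial Bogolyubov conjecture, as stated in [HKL, Conjecture 1], asks for codimension $O(L)$ using some fixed number of summands. Bienvenu and Lê [BL] and Gowers and Milićević [GM] proved a bilinear version of Bogolyubov's theorem, which contains the linear problem as a special case.

The best previous results are as follows.

* For $2A-2A$, Sanders [S] obtained codimension $O(L^4)$. Fei [F] and Hosseini, Kelley and Lovett [HKL] improved this to $O(L^3)$.
* Codimension $O(L^2)$ was obtained for $6A-6A$ by Polcyn, Reiher and Schoen [PRS] (for $p=2$), and for $4A-4A$ in [HKL]. No fixed number of summands was known to give an exponent below $2$.
* Gowers, Green, Manners and Tao [GGMT] obtained codimension $O(L)$ with $L^{O(1)}$ summands.
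* For the bilinear problem, Hosseini and Lovett [HL] obtained $O(L^{80})$, proving the conjecture of [BL].

Our main result is the following.

**Theorem 1.** *Let $A\subseteq G$ have density $\alpha$.*

1. *For every $k\ge2$, the set $kA-kA$ contains a subspace of codimension at most $CkL^{k/(k-1)}$.*
2. *For some $k\le C\ln(2+L)$, the set $kA-kA$ contains a subspace of codimension at most $CL$.*

This gives $O(L^2)$ for $2A-2A$, $O(L^{3/2})$ for $3A-3A$, and $O_\varepsilon(L^{1+\varepsilon})$ with $O(1/\varepsilon)$ summands. We do not obtain $O(L)$ with a fixed number of summands, so the conjecture itself remains open.

There is also a version for small doubling. If $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{O(1)}$ cosets of a subspace of size at most $|A|$ [GGMT, Theorem 1.1]. Applying Theorem 1 in the most popular coset gives a subspace of $kA-kA$ of size at least $\exp(-Ck\ln^{k/(k-1)}(2K))|A|$.

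Write $\mu_A=(|G|/|A|)1_A$. Convolutions and norms use the uniform probability measure.

**Theorem 2.** *Let $k\ge2$ and $0<\varepsilon\le1$. Let $A_1,\dots,A_k\subseteq G$ have density at least $\alpha$, and put $\nu=\mu_{A_1}*\dots*\mu_{A_k}$. There is a subspace $V$ with*
$$\operatorname{codim}V\le CkL\,(L/\varepsilon^2)^{1/(k-1)}\qquad\text{and}\qquad\|\nu-\nu*\mu_V\|_1\le\varepsilon .$$

The exponent $k/(k-1)$ is optimal for every $k$: it matches the lower bound proved for $p=2$ in [HKL, Theorem 4]. The upper bounds in that paper have exponent $3$ for $k=2$ and exponent $2$ for $k=4$.

Both theorems follow from one entropy inequality. Entropies and $\log$ are taken to base $p$. Let $D[X]=\dim G-H[X]$ be the *deficiency* of $X$, and let $\pi_V$ be the quotient map by $V$.

**Theorem 3.** *Let $X,Y$ be independent $G$-valued random variables and let $\delta>0$. There is a subspace $V$ with*
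$$\operatorname{codim}V\le \frac{C\,D[X]\,D[Y]}{\delta}\qquad\text{and}\qquad H[X+Y\mid\pi_VX,\pi_VY]\ge\dim V-\delta .$$

For the bilinear problem, given $P\subseteq G\times G$, put
$$\mathsf h(P)=\{(x-x',y):(x,y),(x',y)\in P\},\qquad \mathsf v(P)=\{(x,y-y'):(x,y),(x,y')\in P\}.$$

**Theorem 4.** *For every $\varepsilon>0$ there is a finite composition $\phi$ of $\mathsf h$ and $\mathsf v$ such that, whenever $P\subseteq G\times G$ has density $\alpha$,*
$$\phi(P)\supseteq\{(x,y)\in V\times W:\ Q_1(x,y)=\dots=Q_r(x,y)=0\}.$$
*Here the $Q_i$ are bilinear forms, $V$ and $W$ are subspaces, $r=O_\varepsilon(L^{1+\varepsilon})$, $\operatorname{codim}W=O_\varepsilon(L^{2+\varepsilon})$ and $\operatorname{codim}V=O_\varepsilon(L^{3+\varepsilon})$.*

**Method.** Intersecting a set with a random translate at most doubles its deficiency. We show that, in the absence of linear structure, this operation multiplies the deficiency of the sum of two independent copies by almost $4$. The deficiency of a sum never exceeds that of a summand. Iterating, we find that the deficiency of the original sum must have been small.

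The one deep input is the polynomial Freiman–Ruzsa theorem [GGMT]. Section 3 deduces a qualitative form of Theorem 3 from it, using the array and "endgame" of [GGMT]. This form is a dense counterpart of a theorem of Cohen and Zakharov [CZ], which suggested it. Iterating sums and fibres is Arıkan's polarization [A], which was combined with Freiman–Ruzsa in [ASSV]. Section 4 uses the sifting argument of Kelley and Meka [KM] to extend the qualitative statement to dependent variables. Section 5 proves the growth by a factor of almost $4$ and bootstraps it to the sharp bound.

## 2. Sources

All random variables take finitely many values. If $X$ takes values in a vector space or a coset $K$, put $D[X\mid a]=\dim K-H[X\mid a]$. We write $D_V$ to stress that $K$ is a coset of $V$. If $K$ is random and determined by $a$, then $\dim K$ is replaced by its mean. Extra conditioning can only increase deficiency.

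Gibbs' inequality says that if $U$ takes values in $K$ and $F\ge0$, then
$$\mathbb E\log F(U)\le D[U]+\log\mathbb E_{x\in K}F(x).\tag{1}$$
For any jointly distributed $X,Y$ with sum $U$, the chain rule gives
$$D[X]+D[Y]-D[X\mid U]=D[U]-I(X;Y).\tag{2}$$

A *source* on $G$ is a $G$-valued random variable $X$ together with a random variable $a$, called its side information. We denote it by $(X\mid a)$, or just $X$, and put $D(X)=D[X\mid a]$. Linear maps act on a source without changing its side information.

Two sources are *equivalent*, written $\cong$, if the random measure $\operatorname{Law}(X\mid a)$, taken up to translation, has the same distribution for both. All constructions below respect equivalence.

For sources $(X\mid a)$ and $(Y\mid b)$, take independent copies and define
$$X\oplus Y=(X+Y\mid a,b),\qquad X\wedge Y=(X\mid X-Y,a,b).$$
Both operations are commutative and associative up to equivalence. We write $X^{\oplus k}$ and $X^{\wedge k}$ for the powers, and put
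$$m_k(X)=D(X^{\oplus k}).$$
For a subspace $V$, let $X_V$ be the source on $V$ obtained from $(X\mid\pi_VX,a)$ by translating each coset of $V$ to $V$.

The following facts are immediate from the definitions and the chain rule. Here $V'\le V\le G$.
$$D(X\oplus Y)\le D(X),\qquad D(X\wedge Y)=D(X)+D(Y)-D(X\oplus(-Y)),\tag{3}$$
$$(X_V)_{V'}\cong X_{V'},\qquad (X\wedge Y)_V\cong X_V\wedge Y_V,\qquad D((X\oplus Y)_V)\le D(X_V\oplus Y_V),\tag{4}$$
$$D(\pi_{V'}X)=D(\pi_VX)+D(\pi_{V'}(X_V)).\tag{5}$$
In particular, $D(X_V)$ and $D(\pi_VX)$ are at most $D(X)$. Also $D(X^{\wedge N})\le ND(X)$, and $m_k(X)$ is nonincreasing in $k$.

Call $Z$ *symmetric* if $\lambda Z\cong Z$ for all $\lambda\in\mathbb F_p^\times$. Symmetry is preserved by $\oplus$, by $\wedge$ and by $Z\mapsto Z_V$.

We measure linear structure by $\kappa(X)$, the least $\kappa\ge0$ such that
$$D(\pi_VX)\le\kappa\operatorname{codim}V\quad\text{for every subspace }V.$$

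**Lemma 5.** *If $Y$ is built from at most $N$ independent copies of $Z$ using $\oplus$ and $\wedge$, then $\kappa(Y)\le\kappa(Z^{\wedge N})$.*

*Proof.* Adding side information cannot decrease $\kappa$. At every occurrence of $\oplus$, reveal all the copies of $Z$ used in the second operand. The resulting source is equivalent to $Z^{\wedge m}$ for some $m\le N$. In turn, $Z^{\wedge N}$ is obtained from $Z^{\wedge m}$ by adding side information. ∎

**Lemma 6.** *Given a source $Z$ and finitely many pairs $(N_t,\varepsilon_t)$ with $N_t\in\mathbb N$ and $\varepsilon_t>0$, there is a subspace $V$ such that*
$$\operatorname{codim}V\le D(Z)\sum_tN_t/\varepsilon_t\qquad\text{and}\qquad\kappa((Z_V)^{\wedge N_t})\le\varepsilon_t\ \text{ for all }t.$$

*Proof.* Choose $V$ to maximize $\sum_t\varepsilon_t^{-1}D(\pi_V(Z^{\wedge N_t}))-\operatorname{codim}V$. Comparison with $G$ gives the first claim. Comparison with each $V'\le V$, using (4) and (5), gives the second. ∎

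Call $M>0$ *$\eta$-admissible* if, for every $G$ and every symmetric source $Z$ on $G$, there is a subspace $V$ with
$$\operatorname{codim}V\le M\,D(Z)\qquad\text{and}\qquad m_2(Z_V)\le\eta\,D(Z).$$
Our goal is to show that $C/\eta$ is $\eta$-admissible. The next lemma then removes the symmetry assumption.

**Lemma 7.** *Let $M$ be $\eta$-admissible, and let $X,Y$ be sources with $D(X)\ge D(Y)$. There is a subspace $V$ with $\operatorname{codim}V\le M\,D(Y)$ and $D(X_V\oplus Y_V)\le2p^2\eta\,D(X)$.*

*Proof.* If $D(Y)=0$, take $V=G$. Otherwise choose $\lambda\in\mathbb F_p^\times$ uniformly. Let $Z$ be $\lambda Y$ with probability $1/2$, be $\lambda X$ with probability $D(Y)/(2D(X))$, and be uniform on $G$ otherwise. Include these choices in the side information.

Then $Z$ is symmetric and $D(Z)=D(Y)$. Consider the event that one of two copies of $Z$ is $X$ and the other is $Y$, both with $\lambda=1$. It shows that, for every $V$,
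$$m_2(Z_V)\ge\frac{D(Y)}{2p^2D(X)}\,D(X_V\oplus Y_V).$$
Now apply admissibility to $Z$. ∎

## 3. A qualitative theorem

**Proposition 8.** *For every $\eta>0$ there is an $\eta$-admissible $M$.*

We use the entropic polynomial Freiman–Ruzsa theorem [GGMT, Theorem 1.3]. Let $X'$ be an independent copy of $X$, and put $d=H[X-X']-H[X]$. The theorem gives a subspace $V$ such that
$$H[X+U_V]-\tfrac12H[X]-\tfrac12\dim V\le Cd,$$
where $U_V$ is uniform on $V$ and independent of $X$. Since $H[X+U_V]=\dim V+H[\pi_VX]\ge H[X]$, this implies
$$H[\pi_VX]\le Cd\qquad\text{and}\qquad\dim V\le H[X]+Cd.\tag{6}$$

In this section $Z$ is a symmetric source and $n=\dim G$. Take an $r\times k$ array $(Z_{ij})$ of independent copies of $Z$. Let $a$ be all their side information, $\mathbf R$ the vector of row sums, $\mathbf C$ the vector of column sums, and $W$ the total sum. Define the *children* of $Z$ by
$$Z^{(1)}=Z^{\oplus r},\qquad Z^{(i)}=Z^{\oplus(i-1)}\wedge Z\quad(2\le i\le r).$$
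By (3), $\sum_iD(Z^{(i)})=rD(Z)$.

**Lemma 9.** $\displaystyle 0\le I(\mathbf R;\mathbf C\mid W,a)\le\sum_{i=1}^rm_k(Z^{(i)})-r\,m_k(Z)$.

*Proof.* Let $S_i\in G^k$ be the sum of the first $i$ rows, so that $S_r=\mathbf C$. Let $\sigma:G^k\to G$ add the coordinates. By the chain rule and independence of the rows,
$$H[\mathbf R\mid\mathbf C,a]\ge\sum_{i=2}^rH[\sigma S_{i-1}\mid S_i,\dots,S_r,a]=\sum_{i=2}^rH[\sigma S_{i-1}\mid S_i,a]=\sum_{i=2}^r\big(n-m_k(Z^{(i)})\big).$$
Subtract this from $H[\mathbf R\mid W,a]=r(n-m_k(Z))-(n-m_k(Z^{(1)}))$. ∎

Let $J(Z)$ denote this mutual information when $r=k=p$.

**Lemma 10.** $m_{p(p-1)}(Z)\le C\,J(Z)+4\,\kappa(Z\wedge Z)\,D(Z)$.

*Proof.* Write $J=J(Z)$ and $b=(W,a)$. Index the array by $\mathbb F_p^2$, and put
$$U_1=\sum_{i,j} iZ_{ij},\qquad U_2=\sum_{i,j} jZ_{ij},\qquad U_3=-U_1-U_2.$$
Permuting the array shows that the three entropies $H[U_l\mid b]$ have a common value $h$. Symmetry of $Z$ gives
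$$h\le H[U_1\mid a]=n-m_{p(p-1)}(Z).$$
As $U_1$ is a function of $\mathbf R$ and $U_2$ is a function of $\mathbf C$, we have $H[U_1\mid\omega]\ge h-J$, where $\omega=(U_2,b)$.

*Finding a subspace.* Let $(U_1',U_3')$ be a conditionally independent copy of $(U_1,U_3)$ given $\omega$. The variable $U_1-U_1'=U_3'-U_3$ is a function of $(U_1,U_1')$ and also of $(U_3,U_3')$. Submodularity gives
$$H[U_1-U_1'\mid b]\le4h-H[U_1,U_3,U_1',U_3'\mid b]=3h-2H[U_1\mid\omega]\le h+2J.$$
Hence $H[U_1-U_1'\mid\omega]-H[U_1\mid\omega]\le3J$. Applying (6) for each value of $\omega$, we get a subspace $V=V(\omega)$ with
$$H[\pi_VU_1\mid\omega]\le CJ,\qquad\mathbb E\operatorname{codim}V\ge m_{p(p-1)}(Z)-CJ.\tag{7}$$

*Bounding its codimension.* Condition on $a$, on all $Z_{ij}$ with $i\notin\{0,1\}$, and on all the sums $Z_{0j}+Z_{1j}$. This information determines $\omega$. Given it, the $Z_{1j}$ are independent, and $U_1$ is a translate of $\sum_jZ_{1j}$.

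Let $\rho_j$ be the conditional law of $Z_{1j}$. The random measures $\rho_0$ and $\rho_1$ depend on different columns, so they are independent. Each is the conditional law of a source equivalent to $Z\wedge Z$. By (7),
$$\mathbb E\,H[\pi_V\rho_j]\le CJ\qquad(j=0,1).\tag{8}$$

Choose $V_0$, as a function of $\rho_0$ alone, to maximize $\frac12\operatorname{codim}V_0-H[\pi_{V_0}\rho_0]$. Comparison with $G$ gives $\operatorname{codim}V_0\le2D[\pi_{V_0}\rho_0]$. Therefore $\mathbb E\operatorname{codim}V_0\le4D(Z)$.

Comparison with $V\cap V_0$, together with subadditivity of entropy, gives
$$\operatorname{codim}V-\operatorname{codim}(V+V_0)=\operatorname{codim}(V\cap V_0)-\operatorname{codim}V_0\le2H[\pi_V\rho_0].$$
Also,
$$\operatorname{codim}(V+V_0)=D[\pi_{V+V_0}\rho_1]+H[\pi_{V+V_0}\rho_1]\le D[\pi_{V_0}\rho_1]+H[\pi_V\rho_1].$$
Since $V_0$ is independent of $\rho_1$, we have $\mathbb E\,D[\pi_{V_0}\rho_1]\le\kappa(Z\wedge Z)\,\mathbb E\operatorname{codim}V_0$. With (8), these inequalities give
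$$\mathbb E\operatorname{codim}V\le CJ+4\kappa(Z\wedge Z)D(Z).$$
Compare this with (7). ∎

*Proof of Proposition 8.* Let $\mathcal Q(k)$ be the following statement: for every $\eta>0$ there are $N$ and $\varepsilon>0$ such that every symmetric source with $\kappa(Z^{\wedge N})\le\varepsilon$ satisfies $m_k(Z)\le\eta D(Z)$. By Lemma 6, $\mathcal Q(2)$ implies that $N/\varepsilon$ is $\eta$-admissible. So it suffices to prove $\mathcal Q(2)$.

*First, $\mathcal Q(k)$ holds for all $k\ge p(p-1)$.* Take $r=p$. Let $Z_0=Z$, and let $Z_{t+1}$ be a uniformly random child of $Z_t$. Then $\mathbb ED(Z_t)=D(Z)$. By Lemma 9, $\mathbb E\,m_k(Z_t)$ is nondecreasing in $t$ for every $k$, and
$$\sum_{t<T}\mathbb EJ(Z_t)\le p\,\mathbb E\,m_p(Z_T)\le pD(Z).$$
Apply Lemma 10 to $Z_t$, take expectations, and average over $t<T$. Using Lemma 5, we get
$$m_{p(p-1)}(Z)\le\big(C/T+4\kappa(Z^{\wedge2p^T})\big)D(Z).$$
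This proves the claim.

*Second, $\mathcal Q(2k)$ implies $\mathcal Q(k)$ for even $k$.* Fix $T$, and let $N,\varepsilon$ be given by $\mathcal Q(2k)$ for $\eta=T^{-2}$. Suppose that $\kappa(Z^{\wedge2^TN})\le\varepsilon$. Put
$$Y_t=(Z^{\oplus k/2})^{\wedge2^t},\qquad s_t=m_2(Y_t).$$
By (3), $D(Y_{t+1})=2D(Y_t)-s_t$. Hence
$$\sum_{t<T}2^{-t}s_t\le2D(Z).\tag{9}$$

Revealing the differences between corresponding summands turns $Y_t$ into $(Z^{\wedge2^t})^{\oplus k/2}$. So for $t<T$,
$$m_4(Y_t)\le m_{2k}(Z^{\wedge2^t})\le2^tT^{-2}D(Z).$$
Lemma 9 for a $2\times2$ array gives $s_{t+1}\ge2s_t-m_4(Y_t)$. Therefore $2^{-t}s_t\ge s_0-D(Z)/T$ for $t<T$. By (9), $m_k(Z)=s_0\le3D(Z)/T$, as required.

Starting from a power of two that is at least $p(p-1)$, we descend to $\mathcal Q(2)$. ∎

## 4. Spread functions

Call $F:G\to[0,\infty)$ *$\varepsilon$-spread* if $\mathbb E_{x\in K}F(x)\le p^{\varepsilon\operatorname{codim}K}$ for every coset $K$, including $K=G$. For a function on a coset we use the same definition with relative codimension. A *density* is a nonnegative function of mean $1$.

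**Lemma 11.** *Let $M$ be $\eta$-admissible, and let $f,g$ be $\varepsilon$-spread densities bounded by $p^s$. For every integer $j\ge1$,*
$$\log\|f*g\|_j\le(2p^2\eta+\varepsilon M)\,js.$$

*Proof.* For $\mathbf x\in G^j$ put
$$f_{\mathbf x}(y)=\prod_{i=1}^jf(y+x_i),\qquad w_f(\mathbf x)=\mathbb E_yf_{\mathbf x}(y),\qquad N_f=\mathbb E_{\mathbf x}w_f(\mathbf x)^2\ge1.$$
By Cauchy–Schwarz,
$$\|f*g\|_j^j=\mathbb E_{\mathbf x}w_f(\mathbf x)w_g(-\mathbf x)\le(N_fN_g)^{1/2}.$$
So it suffices to prove the stated bound for $j^{-1}\log N_f$.

Let $\nu(u)=\mathbb E_yf(y)f(y-u)$. This is an average of translates of $f$, so it is $\varepsilon$-spread. Sample $\mathbf x$ with density $w_f^2/N_f$. Given $\mathbf x$, sample $Y,Y'$ independently with density $f_{\mathbf x}/w_f(\mathbf x)$. Then $U=Y-Y'$ has density $\nu^j/N_f$. The deficiencies of $U$ and $\mathbf x$ are nonnegative, so
$$\mathbb E\log\nu(U)\ge j^{-1}\log N_f\qquad\text{and}\qquad\mathbb E\log w_f(\mathbf x)\ge0.$$

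Let $d_{\mathbf x}$ be the deficiency of $Y$ given the value $\mathbf x$. Then $d_{\mathbf x}\le js-\log w_f(\mathbf x)$, and hence $\mathbb Ed_{\mathbf x}\le js$.

For fixed $\mathbf x$, apply Lemma 7 to $Y$ and $-Y'$. By (4), it gives $V$ with $\operatorname{codim}V\le Md_{\mathbf x}$ and $D(U_V)\le2p^2\eta d_{\mathbf x}$, conditionally on $\mathbf x$. Applying (1) on each coset of $V$ yields
$$\mathbb E[\log\nu(U)\mid\mathbf x]\le(2p^2\eta+\varepsilon M)\,d_{\mathbf x}.$$
Average over $\mathbf x$. ∎

From now on we use the following choice of parameters:
$$0<\theta\le\frac1{36},\qquad M\text{ is }\frac{\theta^4}{8p^2}\text{-admissible},\qquad\varepsilon=\frac{\theta^5}{4M}.\tag{10}$$

**Proposition 12.** *Assume (10), and let $F$ be $\varepsilon$-spread. For any jointly distributed $G$-valued $X,Y$,*
$$(1-2\theta)\,\mathbb E\log F(X+Y)\le I(X;Y)+\theta\,(D[X]+D[Y]).$$

*Proof.* We may assume that $F$ is not identically zero. Let $s\ge0$ satisfy $F\le p^s$.

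Consider all subspaces $V$, and all joint laws $P$ of a pair $(X,Y)$ such that each variable lies in a single coset of $V$ and $F(X+Y)>0$. By compactness we can maximize
$$\Psi(P,V)=\mathbb E\log F(X+Y)-I(X;Y)-\theta(D_V[X]+D_V[Y])-\varepsilon\operatorname{codim}V.$$
We claim that the maximum $\Psi_*$ is at most $2\theta s$. To prove this, assume $\Psi_*\ge0$ and fix a maximizer $(P,V)$.

*The effect of conditioning.* We have $\Psi(P,V)=\mathbb E_P\psi$, where
$$\psi(x,y)=\log\frac{F(x+y)\,\big(P_X(x)P_Y(y)\big)^{1-\theta}}{P(x,y)}-2\theta\dim V-\varepsilon\operatorname{codim}V.$$
The first-order condition for a maximum says that $\psi$ is constant on the support of $P$, so it equals $\Psi_*$ there. Thus every law $P'$ on that support satisfies
$$\Psi(P',V)=\Psi_*-\mathrm{KL}(P'\|P)+(1-\theta)\big(\mathrm{KL}(P'_X\|P_X)+\mathrm{KL}(P'_Y\|P_Y)\big).$$
Suppose $P'$ is $P$ conditioned on an event of probability $q>0$ determined by $X$. Then the first two divergences both equal $\log(1/q)$, and so
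$$\Psi(P',V)\ge\Psi_*+\theta\log q.\tag{11}$$

*The marginals are bounded and spread.* Let $f,g$ be the densities of $X,Y$ on their cosets. For the event $X=x$, the left side of (11) is at most $s-\theta\dim V$. Hence $f(x)=q|V|\le p^{s/\theta}$.

Next take the event $X\in K$, where $K$ is a coset of a subspace $V'\le V$ of relative codimension $r$. Conditioning further on $\pi_{V'}Y$ lowers both $H[X,Y]$ and $H[Y]$ by the same amount, which is at most $r$. It does not increase $H[X]$. So it lowers $\Psi$ by at most $\theta r$ on average.

Replacing $V$ by $V'$ then raises $\Psi$ by $(2\theta-\varepsilon)r$. Maximality and (11) give $\theta\log q+(\theta-\varepsilon)r\le0$. In other words,
$$\mathbb E_Kf=qp^r\le p^{\varepsilon r/\theta}.$$
Thus $f$ is $(\varepsilon/\theta)$-spread. The same two conclusions hold for $g$.

*Bounding the maximum.* Put $U=X+Y$. Since $\Psi_*\ge0$,
$$D_V[U]\le I(X;Y)+D_V[X]+D_V[Y]\le s/\theta.$$
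Let $j=\lceil\theta^{-2}\rceil$, and identify the cosets with $V$ by translation. Then
$$\begin{aligned}\Psi_*&\le D_V[U]-I(X;Y)\\&=\mathbb E\log\big(f(X)g(U-X)\big)-D_V[X\mid U]\\&\le\mathbb E\log(f*g)(U)\\&\le\log\|f*g\|_j+D_V[U]/j.\end{aligned}$$
The first line uses (1) and the spreadness of $F$. The second is (2). The third is (1) conditionally on $U$, and the fourth is (1) applied to $(f*g)^j$.

Lemma 11, applied in $V$, now gives
$$\Psi_*\le\frac s\theta\Big(\frac{\theta^4j}2+\frac1j\Big)\le2\theta s.$$
This proves the claim. Taking $V=G$, we conclude that every pair $(X,Y)$ satisfies
$$\mathbb E\log F(X+Y)\le I(X;Y)+\theta(D[X]+D[Y])+2\theta s.\tag{12}$$

*Removing the upper bound on $F$.* The function $F^{\otimes N}$ is $\varepsilon$-spread on $G^N$. To see this, average over a coset one coordinate at a time. The codimension of a coset is the sum of the codimensions of its projection and of a fibre.

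Now put $s=\mathbb E\log F(X+Y)$, which we may assume is positive. Apply (12) to $\min(F^{\otimes N},p^{Ns})$ and $N$ independent copies of $(X,Y)$. By the law of large numbers, the left side is $Ns-o(N)$. Divide by $N$ and let $N\to\infty$. ∎

Every distribution can be split efficiently into spread pieces.

**Lemma 13.** *Let $U$ be $G$-valued and let $\varepsilon>0$. There is a random coset $K$ containing $U$ such that the conditional density $F_K$ of $U$ on $K$ is always $\varepsilon$-spread, and*
$$\mathbb E\log F_K(U)+\varepsilon\,\mathbb E\operatorname{codim}K\le D[U].$$
*Both terms on the left are nonnegative.*

*Proof.* Write the law of $U$ as $\sum_K\rho_K$, where $\rho_K$ is a nonnegative measure on the coset $K$. Choose this decomposition to minimize $\sum_K\Phi_K(\rho_K)$, where
$$\Phi_K(\rho)=\sum_{x\in K}\rho(x)\Big(\log\frac{|K|\rho(x)}{\rho(K)}+\varepsilon\operatorname{codim}K\Big).$$
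The decomposition defines a joint law for $(U,K)$. Comparison with the trivial decomposition gives the displayed inequality. Its first term is a conditional deficiency, so it is nonnegative.

Each $\Phi_K$ is convex and homogeneous of degree one, and is therefore subadditive. Let $K'\subsetneq K$ be a coset with $\rho_K(K')>0$. Move $t\rho_K|_{K'}$ from $\rho_K$ to $\rho_{K'}$. Using subadditivity for $\Phi_{K'}$ and differentiating $\Phi_K$, we see that the objective changes by at most
$$t\rho_K(K')\big(\varepsilon(\dim K-\dim K')-\log\mathbb E_{K'}F_K\big)+o(t)\qquad(t\downarrow0).$$
By minimality the bracket is nonnegative. This is the required spreadness. ∎

## 5. Fourfold growth and the sharp bound

**Proposition 14.** *Assume (10). Let $X_1,X_2,X_3$ be symmetric sources with $\kappa(X_3)\le\theta\varepsilon$. Then*
$$D(X_1\oplus X_3)+D(X_2\oplus X_3)-D\big((X_1\wedge X_2)\oplus X_3\big)\le3\theta\sum_{i<j}D(X_i\oplus X_j).$$

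*Proof.* Take the sources independent, with side information $a=(a_1,a_2,a_3)$. Put
$$X=X_1-X_3,\qquad Y=X_3-X_2,\qquad U=X+Y=X_1-X_2.$$
By symmetry, the left side of the proposition is
$$\Gamma=D[X\mid a]+D[Y\mid a]-D[X\mid U,a].$$
We may assume that $\Gamma\ge0$.

Apply Lemma 13 to $U$ for each value of $(a_1,a_2)$. Sample the coset $K$ from its conditional law given $(U,a_1,a_2)$, using fresh randomness. Let $V$ be the direction of $K$, and put $\omega=(a,K,\pi_VX)$.

Conditioning on $K$ does not decrease the first two terms of $\Gamma$, and it leaves the third unchanged. Given $K$, the variables $\pi_VX$ and $\pi_VY$ determine each other. So (2) gives
$$\begin{aligned}\Gamma&\le D[U\mid a,K]-I(X;Y\mid a,K)\\&=\mathbb E\operatorname{codim}K+\mathbb E\log F_K(U)-H[\pi_VX\mid a,K]-I(X;Y\mid\omega)\\&=D[\pi_VX\mid a,K]+\big(\mathbb E\log F_K(U)-I(X;Y\mid\omega)\big).\end{aligned}\tag{13}$$

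For the first term, condition also on $X_1$. The pair $(X_3,a_3)$ is independent of $(X_1,a_1,a_2,K)$, so
$$D[\pi_VX\mid a,K]\le\kappa(X_3)\,\mathbb E\operatorname{codim}K\le\theta D[U\mid a].$$

For the second term, fix $\omega$. Then $X$ and $Y$ lie in fixed cosets of $V$ whose sum is $K$. Apply Proposition 12 in $V$ with the function $F_K$, and average over $\omega$. This bounds the second term of (13) by
$$2\theta\,\mathbb E\log F_K(U)+\theta\big(D_V[X\mid\omega]+D_V[Y\mid\omega]\big).$$
Here $\mathbb E\log F_K(U)\le D[U\mid a]$ by Lemma 13. Moreover, using $\Gamma\ge0$ in the last step,
$$D_V[X\mid\omega]\le D[X\mid a,K]\le D[X\mid U,a]\le D[X\mid a]+D[Y\mid a].$$
The same bound holds for $D_V[Y\mid\omega]$, because $D[Y\mid U,a]=D[X\mid U,a]$. Altogether,
$$\Gamma\le3\theta D[U\mid a]+2\theta\big(D[X\mid a]+D[Y\mid a]\big).\qquad∎$$

**Corollary 15.** *Assume (10). If $Z$ is symmetric and $\kappa(Z\wedge Z)\le\theta^6/(4M)$, then*
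$$m_2(Z\wedge Z)\ge(2-9\theta)^2\,m_2(Z).$$

*Proof.* Put $s=m_2(Z)$ and $s'=D((Z\wedge Z)\oplus Z)$. Then $s'\ge s$ and $\kappa(Z)\le\kappa(Z\wedge Z)\le\theta\varepsilon$. Proposition 14 for $(Z,Z,Z)$ gives $s'\ge(2-9\theta)s$. For $(Z,Z,Z\wedge Z)$ it gives $m_2(Z\wedge Z)\ge(2-9\theta)s'$. ∎

**Theorem 16.** *For every $\eta>0$, the number $C/\eta$ is $\eta$-admissible.*

*Proof.* For $\eta\ge1$ we can take $V=G$, so assume $\eta<1$. Let $Z$ be symmetric. For $1\le t\le T$, let $\theta_t,M_t$ be as in (10).

Apply Lemma 6 with $N_t=2^t$ and $\varepsilon_t=\theta_t^6/(4M_t)$. Then apply Corollary 15 to $(Z_V)^{\wedge2^{t-1}}$ for each $t$. Since $m_2((Z_V)^{\wedge2^T})\le2^TD(Z)$, we obtain
$$\operatorname{codim}V\le D(Z)\sum_{t=1}^T\frac{2^t}{\varepsilon_t},\qquad m_2(Z_V)\le2^TD(Z)\prod_{t=1}^T(2-9\theta_t)^{-2}.\tag{14}$$
We use (14) twice.

First take every $\theta_t=1/36$, and take every $M_t$ equal to one constant supplied by Proposition 8. As $(7/4)^2>3$, we get
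$$\operatorname{codim}V\le C2^TD(Z),\qquad m_2(Z_V)\le(2/3)^TD(Z).$$
Since $2\le(3/2)^2$, it follows that $C\eta^{-2}$ is $\eta$-admissible for all $\eta<1$.

We may therefore take $M_t=C\theta_t^{-8}$, so that $\varepsilon_t=c\theta_t^{14}$. Now choose
$$\theta_t=\frac{2^{-(T-t)/28}}{36}.$$
Then $\varepsilon_t\ge c2^{-(T-t)/2}$, and $\sum_t\theta_t$ is bounded independently of $T$. So (14) becomes
$$\operatorname{codim}V\le C2^TD(Z),\qquad m_2(Z_V)\le C2^{-T}D(Z).$$
Take the least $T\ge1$ with $C2^{-T}\le\eta$. ∎

Combine Theorem 16 with Lemma 7. We find that for all sources $X,Y$ and all $\delta>0$, there is a subspace $V$ with
$$\operatorname{codim}V\le C\,D(X)D(Y)/\delta\qquad\text{and}\qquad D(X_V\oplus Y_V)\le\delta.\tag{15}$$
Theorem 3 is the case without side information.

## 6. Proofs of Theorems 1 and 2

Let $S,S'$ be independent $G$-valued random variables, and let $V\le G$. Apply (15) to the sources $S_V$ and $S'_V$ on $V$. By (4), there is $V'\le V$ with
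$$\dim(V/V')\le C\,D(S_V)D(S'_V)/\delta\qquad\text{and}\qquad D((S+S')_{V'})\le\delta.\tag{16}$$
If $S$ has density $\nu$, then $D(S_V)=\mathrm{KL}(\nu\,\|\,\nu*\mu_V)$. Pinsker's inequality gives
$$\|\nu-\nu*\mu_V\|_1^2\le2(\ln p)\,D(S_V).\tag{17}$$
Put $\ell=L/\ln p$.

*Proof of Theorem 2.* Let the $X_i$ be independent and uniform on the $A_i$, so that $D[X_i]\le\ell$. Put $S_i=X_1+\dots+X_i$ and $R=(2L/\varepsilon^2)^{1/(k-1)}$.

Starting with $V_1=G$, apply (16) successively to $S_i$ and $X_{i+1}$, with $\delta=\ell R^{-i}$. This gives subspaces $V_1\ge\dots\ge V_k$ with
$$D((S_i)_{V_i})\le\ell R^{1-i}\qquad\text{and}\qquad\dim(V_i/V_{i+1})\le CR\ell.$$
So $\operatorname{codim}V_k\le CkR\ell$ and $D((S_k)_{V_k})\le\varepsilon^2/(2\ln p)$. Now apply (17). ∎

*Proof of Theorem 1.* Let $\nu$ be the $k$-fold convolution of $\mu_A$, and suppose that $\|\nu-\nu*\mu_V\|_1\le1/2$. For $v\in V$ we then have $\|\nu(\cdot+v)-\nu\|_1\le1$, and hence
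$$\mathbb E_x\,\nu(x)\nu(x+v)\ge\big(\mathbb E_x\min(\nu(x),\nu(x+v))\big)^2\ge\tfrac14.\tag{18}$$
In particular $V\subseteq kA-kA$. So part 1 follows from Theorem 2.

For part 2, let $S_i$ be the sum of $2^i$ independent uniform elements of $A$. Put $e_i=2^i+i-1$ and $V_0=G$. Applying (16) to two copies of $S_i$, we get subspaces $V_0\ge V_1\ge\cdots$ with
$$D((S_i)_{V_i})\le\ell2^{-e_i}\qquad\text{and}\qquad\dim(V_i/V_{i+1})\le C\ell2^{e_{i+1}-2e_i}=C\ell2^{2-i}.$$
Every $V_i$ therefore has codimension $O(L)$. Take the first $i$ with $L2^{-e_i}\le1/8$. Then $k=2^i=O(\ln(2+L))$, and (17) and (18) show that $V_i\subseteq kA-kA$. ∎

## 7. The bilinear theorem

We follow the scheme of Hosseini and Lovett [HL], with our results as input. We also need the following standard consequence of the Balog–Szemerédi–Gowers and polynomial Freiman–Ruzsa theorems. It is [BL, Lemma 9], with Sanders' bound replaced by [GGMT, Theorem 1.1].

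> $(*)$ Let $f$ map a subset of a finite $\mathbb F_p$-space $G'$ into another such space. If the graph of $f$ contains at least $\beta|G'|^3$ additive quadruples, then $f$ agrees with an affine map on at least $(\beta/2)^{O(1)}|G'|$ points.

*Proof of Theorem 4.* Fix a large power of two $k$, and put $\lambda=k/(k-1)$. Constants may now depend on $k$.

Call a subspace $U$ of the dual $G^*$ *available at $y$* if the current set contains $U^\perp\times\{y\}$. Any subspace containing an available one is available. We use two rules.

* If $U$ is available at $y$ and $U'$ at $y'$, then after applying $\mathsf v$, the space $U+U'$ is available at $y-y'$.
* If $U$ and $U'$ are both available at $y$, then after applying $\mathsf h$, the space $U\cap U'$ is available at $y$.

**Step 1: subspaces in every row.** At least an $\alpha/2$ proportion of the rows of $P$ have density at least $\alpha/2$. Apply Theorem 1 to each such row, and then to the set of their indices. After a number of operations depending only on $k$, we get a subspace $G'$ and an available $U_y$ for every $y\in G'$. Both $\operatorname{codim}G'$ and all the $\dim U_y$ are at most some positive integer $d=O(L^\lambda)$.

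**Step 2: linear dependence on a dense set.** For $y,z,w\in G'$, put $(y_1,y_2,y_3,y_4)=(y+z,z,y+w,w)$. After applying $\mathsf v$ and then $\mathsf h$, the space
$$K=(U_{y_1}+U_{y_2})\cap(U_{y_3}+U_{y_4})$$
is available at $y$.

We build a list of affine maps $G'\to G^*$, starting with the empty list. Let $U'_y$ be the span of those values at $y$ of listed maps that lie in $U_y$. Suppose that $K\not\subseteq U'_{y_1}+U'_{y_2}$ for at least half of the triples $(y,z,w)$. Each such triple has a relation
$$\xi_1-\xi_2=\xi_3-\xi_4,\qquad\xi_i\in U_{y_i},$$
in which $\xi_i\notin U'_{y_i}$ for $i=1$ or $i=2$.

Choose $f_i(y)\in U_y$ uniformly and independently, for $1\le i\le4$ and $y\in G'$. For some such choice and some $i_0\in\{1,2\}$, a proportion at least $p^{-4d}/4$ of the triples satisfy
$$f_1(y_1)-f_2(y_2)=f_3(y_3)-f_4(y_4)\qquad\text{and}\qquad f_{i_0}(y_{i_0})\notin U'_{y_{i_0}}.$$
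Restrict $f_{i_0}$ to $\{y:f_{i_0}(y)\notin U'_y\}$. Hölder's inequality for the Fourier transforms of the four graphs shows that the restricted graph has at least $p^{-O(d)}|G'|^3$ additive quadruples. By $(*)$, we can add a map to the list that raises $\mathbb E_y\dim U'_y$ by at least $p^{-O(d)}$.

Since $\dim U'_y\le d$, the process stops with at most $p^{O(d)}$ maps. We can then fix $z,w$ such that $K\subseteq U'_{y+z}+U'_z$ for at least half of all $y$. Each $U'_{y+z}$ is spanned by the values of at most $d$ listed maps.

Pigeonholing the choice of these maps gives a set $T\subseteq G'$ of density $\tau\ge p^{-O(d^2)}$, a space $\mathcal L$ of linear maps with $\dim\mathcal L\le d$, and a subspace $Z\le G^*$ with $\dim Z\le2d$, such that
$$Z+\mathcal L(y)\text{ is available at every }y\in T.\tag{19}$$
Here $\mathcal L(y)=\{\Lambda(y):\Lambda\in\mathcal L\}$.

**Step 3: from the dense set to a subspace.** Choose an integer $\rho=O(d^2)$ with $p^{4kd-\rho}<\tau^{4k}/16$. Whenever some nonzero $\Lambda\in\mathcal L$ has rank less than $\rho$ as a map to $G^*/Z$, add its image to $Z$ and replace $\mathcal L$ by a complement of $\langle\Lambda\rangle$. This preserves (19). It happens at most $d$ times, so in the end $\dim Z=O(d^3)$.

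Apply Theorem 2 to $T\subseteq G'$ with error $1/2$. It gives a subspace $W\le G'$ of relative codimension $O(d^{2\lambda})$.

Fix $y\in W$. For $\mathbf s=(s_1,\dots,s_{2k-1})\in(G')^{2k-1}$, define $s_{2k}$ by
$$y=s_1+\dots+s_k-s_{k+1}-\dots-s_{2k}.$$
By (18), the set $S_y$ of those $\mathbf s$ with $s_1,\dots,s_{2k}\in T$ has density at least $\tau^{2k}/4$. After $\log_2(2k)$ applications of $\mathsf v$, the space
$$E(\mathbf s)=Z+\mathcal L(y)+\sum_{i<2k}\mathcal L(s_i)$$
is available at $y$ for every $\mathbf s\in S_y$.

If $E(\mathbf s)\cap E(\mathbf s')\ne Z+\mathcal L(y)$, then there are maps in $\mathcal L$ with
$$\Lambda_0(y)+\sum_{1\le i<2k}\big(\Lambda_i(s_i)+\Lambda'_i(s'_i)\big)\in Z$$
and $\Lambda_i\ne0$ for some $i\ge1$. For uniform $\mathbf s,\mathbf s'$, the rank condition and a union bound show that this has probability at most $p^{4kd-\rho}<\tau^{4k}/16$. Hence some $\mathbf s,\mathbf s'\in S_y$ satisfy $E(\mathbf s)\cap E(\mathbf s')=Z+\mathcal L(y)$.

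After one more application of $\mathsf h$, the space $Z+\mathcal L(y)$ is available at every $y\in W$. Take $V=Z^\perp$ and $Q_i(x,y)=\Lambda_i(y)(x)$, where $\Lambda_1,\dots,\Lambda_r$ is a basis of $\mathcal L$. Then
$$r=O(L^\lambda),\qquad\operatorname{codim}W=O(L^{2\lambda^2}),\qquad\operatorname{codim}V=O(L^{3\lambda}).$$
Taking $k$ large enough in terms of $\varepsilon$ completes the proof. ∎
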